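# On the recovery of entire functions from their maximum modulus near infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Blumenthal's problem* asks whether an entire function can be recovered, up to rotations and reflections, from its maximum modulus $M(r)$. We study what can be recovered when $M(r)$ is known for large $r$ only. We construct ambiguous pairs of every integer order $n\ge2$ from Chebyshev polynomials. For instance, $\exp(2z^3-18z^2+54z)$ and $\exp(2z^3+9z^2+27)$ have the same maximum modulus for all $r\ge1$. We then prove that every ambiguous pair of transcendental functions of finite order arises from this construction. The same holds for functions of arbitrary order with infinitely many zeros, where only the quadratic Chebyshev polynomial can occur.

## 1 Introduction

The *maximum modulus* $M_f(r):=\max_{|z|=r}|f(z)|$ is the standard measure of growth of an entire function $f$. It is also a phaseless measurement: it keeps one magnitude per circle and discards both the phase and the place where that magnitude is attained. With $f^*(z):=\overline{f(\bar z)}$, one can therefore only hope to recover $f$ up to the equivalence
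$$f\sim g\ :\iff\ g(z)=c\,f(\omega z)\ \text{ or }\ g(z)=c\,f^*(\omega z),\qquad |c|=|\omega|=1 .$$

We distinguish two settings. In the first, $M_f(r)$ is known for all $r>0$. The assertion that this determines $f$ is *Blumenthal's conjecture* [3], Problem 2.15 in [9]. In the second, which is the natural one for questions of growth, $M_f(r)$ is known for large $r$ only. Two observations frame our work:

- Hayman, Tyler and White [10] proved Blumenthal's conjecture for polynomials with at most four non-zero terms, and the behaviour of $M_f$ near the origin is well understood [7, 5]. We are not aware of a published uniqueness theorem for transcendental functions which uses only large radii.
- Large radii cannot always suffice. On $|z|=r$ we have $\operatorname{Re}(-z^2+4z-2)=r^2-2(\operatorname{Re}z-1)^2$. Hence $\exp(-z^2+4z-2)$ and $\exp(z^2)$ have the same maximum modulus for $r\ge1$. We regard this example as folklore.

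This leads to the following question.

**Question 1.** *Which inequivalent transcendental entire functions have the same maximum modulus for all large $r$? Is completing a square the only mechanism?*

Our contributions are as follows.

1. *Completing a square is not the only mechanism.* Every Chebyshev polynomial $T_n$, $n\ge2$, produces ambiguous pairs (Section 3.1).
2. *In finite order there are no further mechanisms.* In every ambiguous pair, the logarithmic derivatives factor through two explicit Chebyshev polynomials. For functions with finitely many zeros we obtain a necessary and sufficient condition (Theorems 4 and 10).
3. *Zeros make the problem more rigid.* A single zero away from the origin forces $n=2$. This case does occur with infinitely many zeros (Section 3.2). For functions with infinitely many zeros we need no assumption on the order.

We do not answer Question 1 for functions of infinite order with finitely many zeros, and we do not treat polynomials.

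**Remark 1.** The recurring notation is collected in Appendix A.

## 2 Preliminaries and main concepts

We write $\mu_N$ for the group of $N$-th roots of unity. The Chebyshev polynomials are defined by $T_n(\cos\theta)=\cos n\theta$.

### 2.1 The logarithmic derivative and maximum points

For a transcendental entire function $f$, let
$$A_f(z):=zf'(z)/f(z).$$
This function is non-constant, meromorphic, and holomorphic at $0$. Its poles are simple and lie at the non-zero zeros of $f$. There, the residue of $A_f\,dz/z$ is the multiplicity of the zero. If $f$ has finite order and finitely many zeros, then $A_f$ is rational with a pole at infinity.

By Hadamard's theorem, $\log M_f$ is convex in $\log r$. So $a_f(r):=rM_f'(r)/M_f(r)$ exists outside a countable set. We call the radii at which it exists *regular*. A *maximum point* is a point $z\neq0$ with $|f(z)|=M_f(|z|)$.

**Lemma 1.** *We have $a_f(r)\to\infty$, and $A_f(z)=a_f(r)$ at every maximum point of regular modulus $r$.*

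*Proof.* The function $a_f$ is non-decreasing, and if it were bounded then $f$ would be a polynomial. The function $w\mapsto\log|f(ze^w)|-\log M_f(re^{\operatorname{Re}w})$ has a maximum at $w=0$, so its differential vanishes there. ∎

**Lemma 2.** *Suppose that $A_f(z)=cz^N(1+bz^{-j}+O(z^{-j-1}))$ at infinity, with $c\ne0$ and $1\le j<N$. The set of large $z$ with $A_f(z)>0$ consists of $N$ arcs, whose limiting directions $\omega$ satisfy $c\omega^N>0$. For large regular $r$, the maximum points lie on arcs for which $\operatorname{Re}(b\omega^{-j})$ is maximal.*

*Proof.* Each arc can be parametrized by $r=|z|$. Since $A_f$ is positive on it,
$$\frac{d\log|f|}{d\log r}=|A_f|=|c|r^N\big(1+\operatorname{Re}(b\omega^{-j})r^{-j}+o(r^{-j})\big).$$
Integrate, compare the arcs, and use Lemma 1. ∎

### 2.2 Three classical theorems

- **Gross's star theorem** [6]. If $A$ is meromorphic in $\mathbb C$, then a holomorphic germ of $A^{-1}$ continues analytically along almost every ray from its base point.
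- **Wiman's theorem** [8, Chapter 6]. If $U$ is a non-constant subharmonic function in $\mathbb C$ of order less than $1/2$, then $\limsup_{r\to\infty}\min_{|z|=r}U(z)=\infty$.
- **Bishop's theorem** [2], combined with Chow's theorem. An analytic curve in $\mathbb C^2$ which has finite area in $\mathbb P^1\times\mathbb P^1$ is algebraic.

## 3 The maximum modulus near infinity is ambiguous

### 3.1 On Chebyshev pairs

**Definition 1.** Let $n\ge2$ and $j\ge1$ be integers, let $\lambda>0$ and $\tau\ge0$, and put $\beta:=\cos(\pi/n+i\tau)$. Define
$$P(z):=-T_n(\lambda z^j+\cosh\tau),\qquad Q(z):=T_n(\lambda z^j+\beta).$$
Two transcendental entire functions $f,g$ form a *Chebyshev pair of degree $n$* if
$$A_f=B\circ P,\qquad A_g=B\circ Q$$
for some meromorphic function $B=B^*$ on $\mathbb C$.

Note that $P(0)=Q(0)=-\cosh n\tau$. The construction rests on the following identity for real $x$:
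$$|\cos(\tfrac\pi n+ix)-\cosh\tau|=|\cosh x-\beta|=\varrho(x):=2\,\big|\sin(\tfrac{\pi}{2n}+i\tfrac{x+\tau}2)\big|\,\big|\sin(\tfrac{\pi}{2n}+i\tfrac{x-\tau}2)\big|.\tag{1}$$
It follows by writing both differences of cosines as products of sines. The two products differ by conjugating one factor. This is the zero-flipping familiar from phase retrieval [1], applied here to the inverse function of $A_f$. The function $\varrho$ is increasing for $x>\tau$.

**Lemma 3.** *For a Chebyshev pair, $M_f/M_g$ is not constant near $0$. In particular, $f$ is not equivalent to a constant multiple of $g$.*

*Proof.* We have $|T_n'(\cos\theta)|=n|\sin n\theta/\sin\theta|$, and therefore $|T_n'(\beta)|<|T_n'(\cosh\tau)|$. Put $m=A_f(0)=A_g(0)$, and let $c_fz^k$ be the leading term of $A_f-m$. Then $A_g=m+c_gz^k+O(z^{k+1})$ with $|c_g|<|c_f|$. As $r\to0$, $M_f(r)$ is a constant multiple of $r^m(1+|c_f|r^k/k+o(r^k))$, and likewise for $g$. ∎

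**Theorem 4.** *Let $(f,g)$ be a Chebyshev pair for which $B$ is rational and $B(w)\sim cw$ at infinity, with $c>0$. Then $M_f/M_g$ is constant for large $r$.*

*Proof.* Let $z$ be a maximum point of $f$ of large regular modulus $r$. The function $B$ is real and injective near infinity. So Lemma 1 gives $P(z)=\cosh nx$ for some large $x$, and $a_f(r)=B(\cosh nx)$. Thus
$$\lambda z^j+\cosh\tau=\cos(l\pi/n+ix),\qquad l\text{ odd}.$$
Lemma 2, with $N=nj$ and $b=n\cosh\tau/\lambda$, shows that $l\equiv\pm1\pmod{2n}$. By (1), $\lambda r^j=\varrho(x)$.

For $g$ we find in the same way that $a_g(r)=B(\cosh nx')$, where
$$\lambda z^j+\beta=\cos(l\pi/n+ix'),\qquad l\text{ even}.$$
If $n\ge3$, then $|\arg\beta|<\pi/n$, and Lemma 2 gives $l\equiv0$. If $n=2$, then $\beta$ is imaginary, and both values of $l$ give the same modulus. In either case $\lambda r^j=\varrho(x')$.

Hence $x=x'$, and $a_f(r)=a_g(r)$ for all large $r$ outside a countable set. Integration concludes the proof. ∎

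The choice $B(w)=c(w+\cosh n\tau)$ makes $f$ and $g$ exponentials of polynomials of degree $nj$. After multiplying $g$ by a constant, we obtain ambiguous pairs of every integer order at least two.

**Example 1.** The case $n=3$, $j=1$, $\tau=0$ gives, up to equivalence and scaling, the pair in the abstract. It can be checked directly. For $|z|=r$ and $x=\operatorname{Re}z$,
$$2r^3+9r^2+27-\operatorname{Re}(2z^3-18z^2+54z)=(3-2x-r)^2(3+2r-2x).$$
The right-hand side is non-negative, and it vanishes somewhere on the circle if $r\ge1$.

### 3.2 Ambiguous functions with zeros

**Lemma 5.** *In a Chebyshev pair of degree $n\ge3$, the function $B$ has no poles. Hence $f$ and $g$ have no zeros away from the origin.*

*Proof.* Let $w_0$ be a pole of $B$. The poles of $A_g$ are simple and non-zero. So $w_0$ is a simple pole, with residue $R$ say, and it differs from the critical values $\pm1$ of $T_n$.

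Each root $x$ of $T_n=w_0$ yields zeros of $g$ of multiplicity $R/(j(x-\beta)T_n'(x))$. Since $B=B^*$, it also yields zeros of $g^*$ of multiplicity $R/(j(x-\bar\beta)T_n'(x))$. Thus $(x-\beta)/(x-\bar\beta)>0$.

If $\tau>0$, this forces $\operatorname{Re}x=\operatorname{Re}\beta$ for all $n$ roots $x=\cos(\theta+2\pi l/n)$. This is impossible for $n\ge3$.

If $\tau=0$, write the roots of $T_n=-w_0$ as $(v+v^{-1})/2$ with $v\in v_0\mu_n$. The corresponding zeros of $f$ have multiplicities equal to a fixed multiple of $(v+1)/(v-1)$. So the regular polygon $v_0\mu_n$ lies on an open circular arc from $-1$ to $1$. That arc must be half of the unit circle, which is again impossible. ∎

**Example 2.** In degree two there can be infinitely many zeros. For integers $l\ge2$, let
$$p_l(z)=\Big(1-\frac z{l+1}\Big)^{l-1}\Big(1+\frac z{l-1}\Big)^{l+1},\qquad q_l(z)=\frac{l+1}{l-1}\Big(1-\frac{z^2}{l^2-1}\Big)^{l}.$$
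On each circle, $\log|p_l|$ is a concave function of $\operatorname{Re}z$, as is always the case for real zeros (cf. [13]). Its derivative vanishes at $\operatorname{Re}z=1$. For $r\ge1$ this gives
$$M_{p_l}(r)=\frac{l+1}{l-1}\Big(1+\frac{r^2}{l^2-1}\Big)^l=M_{q_l}(r).$$
For both $p_l$ and $q_l$, the maximum points do not depend on $l$. Take the products of the $p_l$ and of the $q_l$ over an infinite set of indices with $\sum1/l<\infty$. They converge and have the same maximum modulus for $r\ge1$. They are inequivalent because their moduli at $0$ differ.

## 4 On the structure of ambiguous pairs

We now turn from constructing ambiguities to excluding them. Throughout this section, $f\not\sim g$ are transcendental entire functions with $M_f(r)=M_g(r)$ for large $r$. We assume one of the following:

- **Case I:** $f$ has infinitely many zeros.
- **Case II:** $f$ and $g$ have finite order and finitely many zeros.

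We put $(A_1,A_2,A_3,A_4):=(A_f,A_f^*,A_g,A_g^*)$.

### 4.1 The maximum points lie on an algebraic curve

We treat $z$ and $\bar z$ as independent variables, a standard device that is also used for maximum points in [11]. Let
$$\mathcal S:=\{(z_1,\dots,z_4)\in\mathbb C^4:\ A_1(z_1)=\dots=A_4(z_4)\in\mathbb C,\ A_i'(z_i)\neq0\text{ for all }i\}.$$
This is a one-dimensional complex manifold with countably many components. Each $z_i$ is a local coordinate on it, and so is the common value $a$ of the $A_i(z_i)$. It carries the involution $\iota(z_1,z_2,z_3,z_4)=(\bar z_2,\bar z_1,\bar z_4,\bar z_3)$.

For large $r$, choose maximum points $z$ of $f$ and $\zeta$ of $g$ of modulus $r$, and put $y_r:=(z,\bar z,\zeta,\bar\zeta)$. By Lemma 1, $y_r\in\mathcal S$ outside a countable set of radii. At $y_r$ we have
$$z_1z_2=z_3z_4.\tag{2}$$
A component on which (2) does not hold identically contains only countably many $y_r$. Hence all but countably many $y_r$ lie on *admissible* components, meaning components which contain some $y_r$ and satisfy (2) identically. These components are invariant under $\iota$.

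**Lemma 6.** *On an admissible component, neither $z_3/z_1$ nor $z_4/z_1$ is constant.*

*Proof.* If $z_3=hz_1$ with $h$ constant, then $|h|=1$ and $A_g(hz)=A_f(z)$. So $g(hz)=cf(z)$, and $|c|=1$ because the maximum moduli agree. This contradicts $f\not\sim g$. For $z_4$, use $g^*$. ∎

**Proposition 7.** *Every admissible component $Y$ lies on an irreducible algebraic curve, and only finitely many such curves occur. In Case I, the functions $z_1,\dots,z_4$ have the same poles on the compact normalization $\bar Y$ of this curve.*

*Proof.* In Case II the $A_i$ are rational and there is nothing to prove. Assume Case I.

*Step 1: simultaneous continuation.* Take finitely many points of $Y$ with the same value of $a$. Take also a path in the $a$-plane along which some coordinates of the first point can be continued.

By Gross's theorem, applied one segment at a time, there is an arbitrarily close polygon along which all coordinates of all the points can be continued. The coordinates that could be continued before stay close to their original continuation. Two branches of $A_i^{-1}$ are either equal all along the polygon or different all along it.

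In particular, a finite subset of a fibre of $z_1$ can be *transported*. We may require that $z_1$ ends in a prescribed open subset of $\mathbb C$, or that a chosen point ends in a prescribed open subset of $Y$.

*Step 2: the fibre near $z_1=0$.* Let $a_0=A_1(0)$. Choose $\eta>0$ such that all $A_i$ are holomorphic and different from $a_0$ on $0<|z|\le\eta$. Choose $\epsilon>0$ such that $|A_i-a_0|>\epsilon$ on $|z|=\eta$ for all $i$. There are $C$ and $k$ with $|z|^k\le C|A_1(z)-a_0|$ for $|z|\le\eta$. We claim that on $Y$,
$$|z_1|<\eta\ \text{ and }\ |a-a_0|<\epsilon\quad\Longrightarrow\quad|z_3|<\eta\ \text{ or }\ |z_4|<\eta.\tag{3}$$

Suppose that (3) fails at $y$, and let $\Omega$ be the component of $\{|A_2-a_0|<\epsilon\}$ containing $z_2(y)$. By Step 1, continuation of $y$ within $|a-a_0|<\epsilon$ brings $z_2$ to a dense subset of $\Omega$. During this continuation no $z_i$ crosses the circle $|z|=\eta$. Hence (2) gives $|z_2|\ge\eta^2/|z_1|$, and so
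$$|A_2(z)-a_0|\ge C^{-1}\eta^{2k}|z|^{-k},\qquad z\in\Omega .$$

As in the theory of direct singularities [4], put $U=\log(\epsilon/|A_2-a_0|)$ on $\Omega$ and $U=0$ elsewhere. This function is subharmonic, non-constant and $O(\log|z|)$ at infinity. By Wiman's theorem, $\Omega$ contains arbitrarily large circles. Then $a_f$ is bounded, contrary to Lemma 1. This proves (3).

*Step 3: bounded fibres.* This step is a version of Neumann's covering lemma [12]. Write $i\to l$ if $z_l$ takes a bounded number of values on the fibres of $z_i$ in $Y$. This relation is transitive. We show that $1\to3$ or $1\to4$.

Let $L$ bound the valence of $A_3$ and of $A_4$ in $|z|<\eta$. Call a subset of a fibre of $z_1$ a *matching* if both $z_3$ and $z_4$ are injective on it. Transporting a matching close to $z_1=0$ and using (3), we see that it has at most $2L$ points.

Suppose that $1\not\to3$. Take a fibre on which $z_3$ has more than $2L+4L^2$ values, and a maximal matching in it. Every point of the fibre shares $z_3$ or $z_4$ with a point of the matching. So the fibre contains a *star*, that is, $2L+1$ points with equal $z_4$ and distinct $z_3$.

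Suppose that also $1\not\to4$. Take $2L+1$ points in one fibre with distinct $z_4$, and transport a copy of the star next to each of them in turn. Since $z_1$ is a local coordinate, the points already placed persist in nearby fibres. We obtain $2L+1$ stars in one fibre, with distinct values of $z_4$. Choosing one point from each star in turn gives a matching with $2L+1$ points, a contradiction.

We may assume $1\to3$, since the other case is symmetric. Applying $\iota$ gives $2\to4$. Steps 2 and 3 only use that $f$ and $g$ are transcendental, so also $3\to1$ or $3\to2$. In the latter case $4\to1$, and hence $3\to2\to4\to1$. Thus $3\to1$ in both cases.

*Step 4: algebraicity.* Let $C_{13}$ be the irreducible component of $\{A_1(z_1)=A_3(z_3)\}\subset\mathbb C^2$ that contains the projection of $Y$. By Step 1, this projection is open and dense in the regular part of $C_{13}$. So, outside a countable set, both coordinate functions have bounded valence on $C_{13}$. The curve therefore has finite area in $\mathbb P^1\times\mathbb P^1$ and is algebraic.

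The pair $(z_2,z_4)$ lies on the conjugate curve $C_{13}^*$. The function $z_3/z_1=z_2/z_4$ is non-constant by Lemma 6, so all four $z_i$ are algebraic over it. Hence $Y$ lies on an irreducible algebraic curve.

If $A_l$ were rational, then $A_1(z_1)=A_l(z_l)$ would be meromorphic at a pole of $z_1$. This is impossible, because $A_1$ has infinitely many poles. So no $A_i$ is rational. The same argument shows that no $z_l$ is finite at a pole of $z_i$.

At a zero of $z_1$, equation (2) now gives $z_3=0$ or $z_4=0$. Say $z_3=0$. The projection of the curve to $(z_1,z_3)$ is then one of the finitely many components $C$ of $\{A_1(z_1)=A_3(z_3)\}$ through the origin. For each such $C$ on which $z_3/z_1$ is non-constant, (2) cuts out finitely many curves in $C\times C^*$. The case $z_4=0$ is symmetric. ∎

We call the poles of the $z_i$ on $\bar Y$ its *ends*. By Proposition 7, we can fix one curve $\bar Y$ and a sequence $r\to\infty$ along which the points $y_r$ lie on $\bar Y$ and converge to an end $y_0$. This end is fixed by $\iota$, and $|z_i/z_1|\to1$ there.

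### 4.2 On the behaviour at the ends

In Case I, we first need to control the symmetries of $A_f$ at infinity.

**Lemma 8.** *Let $f$ have infinitely many zeros. Suppose that*
$$\gamma(w)=\nu w+c+\sum_{l\ge1}c_le^{-lw/q},\qquad \nu\in\mathbb Q_{>0},\ q\in\mathbb N,$$
*converges in a right half-plane and satisfies $A_f(e^{\gamma(w)})=A_f(e^w)$. Then $\nu=1$ and $\operatorname{Re}c=0$. If $c=0$, then $\gamma$ is the identity.*

*Consequently, $e^{\gamma(w)}$ is a single-valued function of $z=e^w$ near infinity. These functions form a finite cyclic group $\Gamma$.*

*Proof.* The inverse of $\gamma$ has the same form, so we may replace $\gamma$ by it when convenient.

Suppose that $\nu>1$. Then $\gamma^{-1}$ is a contraction in a right half-plane. For $w_0$ far to the right, consider the points $\gamma^{-m}(\gamma^m(w_0)+2\pi i)$. They are defined, differ from $w_0$, and tend to $w_0$. The function $A_f\circ\exp$ takes the same value at all of them, which is impossible.

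Suppose that $\nu=1$ and $\operatorname{Re}c>0$. Let $S$ be a vertical segment of length $2\pi q$, far to the right and free of poles of $A_f\circ\exp$. The derivatives $(\gamma^m)'$ are uniformly close to $1$ on $S$. So the curves $\exp\gamma^m(S)$ are closed, wind monotonically around the origin, and tend to infinity. The integral of $A_f\,dz/z$ over the $m$-th curve equals $\int_SA_f(e^w)(\gamma^m)'(w)\,dw$, which is bounded. By the argument principle, $f$ has finitely many zeros, a contradiction.

For $w$ far to the right, let $\operatorname{mult}(w)$ be the multiplicity of $e^w$ as a zero of $f$. Comparing residues gives
$$\operatorname{mult}(\gamma(w))=\gamma'(w)\operatorname{mult}(w).\tag{4}$$
Suppose that $\gamma(w)=w+be^{-pw}+\dots$ with $b\ne0$ and $p>0$. In the variable $W=e^{pw}$, the map is $W\mapsto W+pb+o(1)$. Start from a large zero of $f$. After replacing $\gamma$ by its inverse if necessary, $\operatorname{Re}(W/b)\ge0$ at this zero. Its orbit $(w_m)$ then stays far to the right, and $W_m\sim mpb$. Hence $\gamma'(w_m)=1-(1+o(1))/m$. By (4), the positive integers $\operatorname{mult}(w_m)$ tend to $0$, a contradiction.

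So $\gamma$ is determined by $c$. In particular $\gamma(w+2\pi i)-2\pi i=\gamma(w)$, which gives single-valuedness. Moreover, the multiplier $e^c$ embeds $\Gamma$ in the unit circle.

If all elements of $\Gamma$ are rotations, then $\Gamma$ is finite because $A_f$ is non-constant. Otherwise some $\gamma'$ is non-constant. By (4) it is real at all large zeros, so these zeros have only finitely many limiting directions. This finite non-empty set of directions is invariant under all multipliers, so $\Gamma$ is again finite. ∎

**Proposition 9.** *After rotating $f$ and $g$, there are $N\ge1$ and convergent series*
$$\psi_i(\xi)=\xi\exp\Big(\sum_{l\ge1}\alpha_{i,l}\,\xi^{-l}\Big),\qquad\psi_2=\psi_1^*,\quad\psi_4=\psi_3^*,$$
*with the following properties.*

1. *The function $\mathcal A=A_i\circ\psi_i$ is independent of $i$ and invariant under $\mu_N$. In Case II, $\mathcal A(\xi)=c\xi^N$ with $c>0$.*
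2. *Near $y_0$ we have $z_i=\psi_i(\xi)$, and a subsequence of the $y_r$ has $\xi>0$.*
3. *Near any end, the coordinates that tend to infinity have the form $z_i=\psi_i(\omega_i\xi)$ with $\omega_i\in\mu_N$. Other coordinates occur only in Case II. They are holomorphic functions of $\xi^{-N}$ with non-zero limit.*

*Proof.* In Case II, rotate so that $z_i(y_r)/r\to1$. Then all $A_i$ have the same leading term $cz^N$, with $c>0$. Define $\psi_i$ by $A_i(\psi_i(\xi))=c\xi^N$ and $\psi_i(\xi)\sim\xi$. At any end $a=\infty$, and the finite poles of the $A_i$ are simple and non-zero. The assertions follow.

In Case I, near an end $y$ we can write $\log z_i=\phi_{i,y}(\log z_1)$, where $\phi_{i,y}$ is a series as in Lemma 8. For $\phi=\phi_{i,y_0}$ we have $\nu=1$. The lemma applies, with $c=0$, to $\phi^{-1}(\phi(w+2\pi i)-2\pi i)$. So all $z_i$ are single-valued functions of $z_1$ near $y_0$, and $1/z_1$ is a local parameter there.

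Thus $\Gamma$ acts near $y_0$ as the group of all biholomorphic germs that fix $y_0$ and preserve $a$. Since $a\circ\iota=\bar a$, this group is normalized by $\iota$. Averaging over the finite group generated by $\Gamma$ and $\iota$ gives a parameter $1/\xi$ in which $\Gamma$ acts as $\mu_N$ and $\iota$ as complex conjugation.

The points $y_r$ are fixed by $\iota$, so they have real $\xi$. After rescaling $\xi$ by a real number and rotating $f$ and $g$, we obtain the first two assertions. The third follows from Lemma 8 applied to $\phi_{i,y_0}^{-1}\circ\phi_{i,y}$. ∎

In Case I, the function $\mathcal A$ has arbitrarily large poles, so $g$ has infinitely many zeros as well. From now on the roles of $f$ and $g$ are symmetric.

### 4.3 Answering Question 1

**Theorem 10 (Main result).** *Let $f$ be a transcendental entire function which has finite order or infinitely many zeros. Let $g\not\sim f$ be entire, with $M_g(r)=M_f(r)$ for all large $r$. Then, after passing to equivalent functions and possibly interchanging them, $(f,g)$ is a Chebyshev pair. Moreover:*

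1. *If one of the two functions has infinitely many zeros, then $n=2$.*
2. *Otherwise $B$ is rational, and $B(w)\sim cw$ at infinity with $c>0$. If in addition $n\ge3$, then $B(w)=c(w+\cosh n\tau)+m$ for an integer $m\ge0$.*

*Proof.* The function $g$ is transcendental and has the same order as $f$. So, after a possible interchange, we are in Case I or Case II. We repeatedly use that a polynomial in the $z_i$ which is bounded at all ends is constant on $\bar Y$.

Put $(\varepsilon_1,\dots,\varepsilon_4)=(1,1,-1,-1)$. At an end, let $I$ be the set of indices $i$ with $z_i=\infty$. By (2), either $I=\{1,2,3,4\}$ and $\omega_1\omega_2=\omega_3\omega_4$, or $I$ consists of one index from $\{1,2\}$ and one from $\{3,4\}$. Taking logarithms in (2) gives
$$\sum_{i\in I}\varepsilon_i\,\alpha_{i,l}\,\omega_i^{-l}=0.\tag{5}$$
This holds for all $l$ in the first case, and for $l<N$ in the second. Let $j\le\infty$ be the least $l$ for which some $\alpha_{i,l}$ is non-zero.

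*Step 1: $j<N$.* If $j\ge N$, then $z_i^N=\xi^N+N\alpha_{i,N}+o(1)$ for $i\in I$. So $\sum\varepsilon_iz_i^N$ is bounded at every end. By (5), it tends to $0$ at $y_0$. The pairs $(z_1^N,z_2^N)$ and $(z_3^N,z_4^N)$ therefore have the same sum and the same product. Hence $z_1^N\equiv z_3^N$ or $z_1^N\equiv z_4^N$, contrary to Lemma 6.

We put
$$n:=N/\gcd(N,j)\ge2,\qquad\alpha_i:=\alpha_{i,j},\qquad X_i:=z_i^j-j\alpha_i.$$
At every end,
$$X_i=\omega_i^j\xi^j+o(1),\qquad i\in I.\tag{6}$$

*Step 2: a linear relation.* By (6) and the conjugate of (5), the function $\sum\varepsilon_i\bar\alpha_iX_i$ is bounded at every end and tends to $0$ at $y_0$. So it vanishes identically. Together with (2), this gives
$$\sum\varepsilon_i\bar\alpha_iz_i^j=2j(|\alpha_1|^2-|\alpha_3|^2),\qquad X_3X_4-X_1X_2=\Delta:=j^2(|\alpha_1|^2-|\alpha_3|^2).\tag{7}$$

If $\Delta=0$, then all $\alpha_i$ are non-zero, and the pairs $(\bar\alpha_1z_1^j,\bar\alpha_2z_2^j)$ and $(\bar\alpha_3z_3^j,\bar\alpha_4z_4^j)$ have the same sum and the same product. This again contradicts Lemma 6. So $|\alpha_1|\ne|\alpha_3|$, and (5) shows that $I=\{1,2,3,4\}$ at every end.

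At $y_0$, equation (5) says that $\operatorname{Re}\alpha_1=\operatorname{Re}\alpha_3$. After interchanging and reflecting $f$ and $g$ if necessary, we have
$$\alpha_1=s+it,\qquad\alpha_3=s+it',\qquad t>t'\ge0,\qquad\Delta=j^2(t^2-t'^2)>0.$$

*Step 3: there are only two asymptotic directions.* In Case I, let $\xi_0$ be a large pole of $\mathcal A$. For $\omega\in\mu_N$, the point $\psi_1(\omega\xi_0)$ is a zero of $f$. Its multiplicity is the residue of $\mathcal A(\xi)\,d\log\psi_1(\omega\xi)$ at $\xi_0$. The quotient of this multiplicity by the one for $\omega=1$ is the real number
$$1-j\alpha_1(\omega^{-j}-1)\xi_0^{-j}+O(\xi_0^{-j-1}).$$
Let $\xi_0\to\infty$ along a sequence with a limiting direction. We find that the regular polygon $\alpha_1\mu_n$ lies on a line. Hence $n=2$ in Case I.

In Case II, $A_f(z)=cz^N(1-N\alpha_1z^{-j}+O(z^{-j-1}))$, and maximum points of $f$ escape in the direction $1$. Lemma 2 gives $\operatorname{Re}(\alpha_1e^{2\pi i/n})\ge\operatorname{Re}\alpha_1$, that is,
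$$-s\ge t\cot(\pi/n).\tag{8}$$

Now consider any end. Normalize $\omega_1=1$, and put $u=\omega_3^j$ and $u'=\omega_4^j$, which lie in $\mu_n$. The conjugate of (5) reads
$$\bar\alpha_1+\alpha_1uu'=\bar\alpha_3u+\alpha_3u'.$$
Since $t\ne\pm t'$, we have $u=1$ if and only if $u'=1$. Otherwise, write $u=e^{2i\theta}$ and $u'=e^{2i\theta'}$ with $\pi/n\le\theta,\theta'\le\pi-\pi/n$. Dividing by $2e^{i(\theta+\theta')}\sin\theta\sin\theta'$ turns the equation into
$$(t-t')\cot\theta+(t+t')\cot\theta'=-2s .$$
The left-hand side is at most $2t\cot(\pi/n)$. By (8), or trivially if $n=2$, we conclude that
$$\theta=\theta'=\pi/n,\qquad s=-t\cot(\pi/n).\tag{9}$$
With $u_0:=e^{2\pi i/n}$, the vector $(\omega_i^j)_i$ is therefore $(1,1,1,1)$ or $(1,u_0^2,u_0,u_0)$ at every end.

*Step 4: the curve covers a conic.* By (6), the functions $X_3-X_4$ and $u_0X_1+X_2-(1+u_0)X_3$ tend to $0$ at every end. So they vanish identically, and (7) becomes
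$$(X_3-X_1)(X_3-u_0X_1)=\Delta.$$
In particular $X_3\not\equiv X_1$. So an end of the second kind exists, and (9) holds.

Put $b=\sqrt\Delta/\sin(\pi/n)$, and define $v$ by $X_3-u_0X_1=\frac b2(1-u_0)v$. Then
$$X_3=\tfrac b2(v+v^{-1}),\qquad X_1=\tfrac b2(v+\bar u_0v^{-1}).$$
Define $\tau\ge0$ by $\cosh\tau=jt/\sqrt\Delta$ and $\sinh\tau=jt'/\sqrt\Delta$, and put $\lambda=1/b$ and $\beta=\cos(\pi/n+i\tau)$. Using (9), we obtain
$$\lambda z_3^j+\beta=\tfrac12(v+v^{-1}),\qquad\lambda e^{i\pi/n}z_1^j+\cosh\tau=\tfrac12\big(e^{i\pi/n}v+e^{-i\pi/n}v^{-1}\big).\tag{10}$$

*Step 5: identification of the pair.* As a function of $v$, $z_3^j$ has a simple zero at $v=e^{i\pi/n-\tau}$. The function $z_1^j$ does not vanish there, since its zeros are $e^{-i\pi/n\pm\tau}$. So, near a point of $\bar Y$ above this value of $v$, the coordinate $z_1$ is a holomorphic function of $z_3^j$. The identity $A_3(z_3)=A_1(z_1)$ then shows that $A_3$ is a function of $z^j$. Hence $a$ is a meromorphic function of $v\in\mathbb C\setminus\{0\}$, invariant under $v\mapsto1/v$.

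Near $y_0$ we have $v\to\infty$, and $v$ is a single-valued function of $z_1^j$. So $A_1$ is also a function of $z^j$, and $a$ is invariant under $v\mapsto\bar u_0/v$.

These two involutions generate a dihedral group of order $2n$. Therefore
$$a=B\big(\tfrac12(v^n+v^{-n})\big)=B(T_n(X_3/b))$$
with $B$ meromorphic in $\mathbb C$. We have $B=B^*$, because $a\circ\iota=\bar a$ and $X_3\circ\iota=\bar X_4=\bar X_3$. By (10),
$$A_g(z)=B\big(T_n(\lambda z^j+\beta)\big),\qquad A_f(z)=B\big(-T_n(\lambda e^{i\pi/n}z^j+\cosh\tau)\big).$$
A rotation of $f$ makes $(f,g)$ a Chebyshev pair.

In Case I we have already shown that $n=2$. In Case II, $B$ is rational with a pole of some order $D$ at infinity, so $N=Dnj$. Then $n=N/\gcd(N,j)=Dn$, and $D=1$. The leading coefficient of $B$ is positive, because $a$ and $X_3$ tend to $+\infty$ along the points $y_r$. The last assertion follows from Lemma 5 and the fact that $A_f(0)$ is a non-negative integer. ∎

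### 4.4 Discussion of Theorem 10

We close with some consequences and limitations.

1. For functions of finite order with finitely many zeros, Theorems 4 and 10 and Lemma 3 give an exact answer. Up to equivalence, order and a constant factor, the ambiguous pairs are precisely the Chebyshev pairs with $B$ as in the second assertion of Theorem 10. For $n\ge3$, they are the explicit functions
$$z^m\exp\Big(c\int_0^z\frac{P(\zeta)-P(0)}{\zeta}\,d\zeta\Big),\qquad z^m\exp\Big(c\int_0^z\frac{Q(\zeta)-Q(0)}{\zeta}\,d\zeta\Big).$$

2. For functions with infinitely many zeros, the theorem gives a strong necessary condition. An ambiguous function must have a logarithmic derivative $zf'/f$ that is a function of $(z^j-z_0)^2$, for some $j$ and $z_0$. Example 2 shows that this case occurs. We do not characterize the functions $B$ for which it does.

3. By Lemma 3, the two members of a Chebyshev pair are distinguished by small radii. So none of these pairs contradicts Blumenthal's conjecture, and Theorem 10 implies that conjecture for the functions it covers.

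4. For functions of infinite order with finitely many zeros, $A_f$ may be periodic, and the conclusion of Lemma 8 can fail. For polynomials, $A_f$ is finite at infinity and may take that value at critical points, so the argument for (5) breaks down. Both cases remain outside our result.

## Appendix A List of symbols

- $M_f$, $f^*$, $f\sim g$: maximum modulus, reflection and equivalence (Section 1).
- $A_f$, $a_f$: the functions $zf'/f$ and $rM_f'/M_f$ (Section 2.1).
- $T_n$, $\mu_N$: Chebyshev polynomials and roots of unity (Section 2).
- $P$, $Q$, $B$, $\beta$: the data of a Chebyshev pair (Definition 1).
- $\mathcal S$, $\bar Y$, $\iota$, $y_r$, $y_0$: the complexified maximum points and their curves (Section 4.1).
- $\psi_i$, $\alpha_{i,l}$, $\omega_i$, $N$: the normal form at the ends (Proposition 9).
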